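\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tors}{\mathrm{torsion}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
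\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Fano Cohomology Flag Manifolds are Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fujita asked whether a Fano manifold with the integral cohomology ring of $\PP^n$ must be $\PP^n$. We settle the corresponding problem for the complete flag manifold $G/B$ of every semisimple group $G$: a Fano manifold with the cohomology ring of $G/B$ is isomorphic to $G/B$. Nothing is assumed about characteristic classes or the ample cone. We also prove that if $G/B$ is a factor of a Fano manifold up to homotopy, then it is a factor as an algebraic variety.
\end{abstract}
\maketitle

\section*{Introduction}

By the work of Hirzebruch--Kodaira \cite{HK} and Yau \cite{Yau}, a compact K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to $\PP^n$. The proof uses the Pontryagin classes as well as the cohomology ring. Fujita \cite{Fujita} conjectured that the ring alone is enough for Fano manifolds, and proved this for $n\leq 5$. The same question can be asked of any rational homogeneous manifold $F$. Namely, if $X$ is Fano, does
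\[
H^*(X;\Z)\cong H^*(F;\Z)\quad\text{imply}\quad X\cong F\ ?
\]
The difficulty is that such an isomorphism is not known in advance to respect the first Chern class, the Todd class or the ample cone.

In this article, we answer the question when $F=G/B$ is the complete flag manifold of a simply connected semisimple complex group $G$. The closest earlier result we know of is the theorem of Weber and Wi\'sniewski \cite{WW} that $G/B$ is rigid in smooth families of Fano manifolds. In that situation, the Chern classes and the ample cone are supplied by the family. Below, $\Z_{(2)}$ is the ring of rational numbers with odd denominator.

\begin{thm}[Proved as Theorem \ref{rigidity}]\label{introA}
Let $X$ be a Fano manifold. Suppose $H^*(X;R)$ and $H^*(G/B;R)$ are isomorphic graded rings, where $R=\Z$ or $R=\Z_{(2)}$. Then $X\cong G/B$.
\end{thm}

In particular, a Fano manifold which is homotopy equivalent, diffeomorphic or symplectomorphic to $G/B$ is isomorphic to it. The theorem is false for $R=\Z[\frac12]$, and it is false for projective manifolds that are not Fano. We do not treat partial flag manifolds, and we say nothing new about Fujita's conjecture for $\PP^n$ itself.

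\subsection*{Flag manifolds as factors}
A complete flag manifold can still be recognized after it is multiplied by an arbitrary space.

\begin{thm}[Proved as Corollary \ref{homotopysplit}]\label{introB}
Let $X$ be a Fano manifold which is homotopy equivalent to $G/B\times M$ for some CW complex $M$. Then there is a Fano manifold $Y$ such that $X\cong G/B\times Y$ as algebraic varieties.
\end{thm}

Both theorems are obtained by reading the Mori theory of $X$ from its cohomology ring, according to the following dictionary.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & Cohomology ring & Mori theory\\
\hline
I) & a definite quadratic relation & fibres of dimension at most one\\
\hline
II) & the Weyl degree formula & no curves of anticanonical degree one\\
\hline
III) & a tensor factor $H^*(G/B)$ & a Weyl chamber factor of the nef cone\\
\hline
\end{tabular}
\end{center}

\subsubsection*{Discussion of I)}
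A Weyl group invariant inner product gives a relation of degree four in $H^*(G/B;\Q)$. This relation is a positive definite quadratic form on curve classes, and it prevents an elementary contraction from collapsing a surface. Combining this with the theorem of Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW}, we get a characterization that involves only $H^2$ and $H^4$.

\begin{thm}[Part of Theorem \ref{characterization}]
A Fano manifold $X$ is a complete flag manifold if and only if $c_1(X)$ is divisible by two and the kernel of $\Sym^2H^2(X;\Q)\to H^4(X;\Q)$ contains a positive definite form.
\end{thm}

\subsubsection*{Discussion of II)}
It remains to find the parity of $c_1(X)$. In general, $H^*(G/B;\Z/2)$ is not generated in degree two, so we cannot compute Steenrod squares from the ring and apply Wu's formula. Instead, we observe that the Hilbert polynomial of $X$ is the Hilbert polynomial of a virtual vector bundle of odd rank on $G/B$. The first Chern class of this virtual bundle provides one half of $c_1(X)$.

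\subsubsection*{Discussion of III)}
In the presence of a second factor, the quadratic relation is only semidefinite, and an extremal ray might mix the two factors. We exclude such rays by comparing residues of the logarithmic derivative of the degree form. The nef cone is then a product, and its two factors give the two projections of $X$.

\subsection*{Organization of the paper}
Section \ref{secquadric} recalls the facts we need, proves the characterization by quadratic relations, and collects examples which show the role of each hypothesis. Theorem \ref{introA} is proved in Section \ref{secparity}, and Theorem \ref{introB} in Section \ref{secsplit}. Appendix \ref{appendix} recovers the group $G$ from the degree form.

\section{Quadratic relations and complete flag manifolds}\label{secquadric}

\subsection{Fano manifolds and flag manifolds, a review}\label{review}
A Fano manifold is a connected smooth complex projective variety $X$ with $-K_X$ ample. It is simply connected, $\Pic X=H^2(X;\Z)$ is torsion free, and $\chi(\cO_X)=1$. We write line bundles additively. We use the following consequences of the cone and base point free theorems \cite[Theorems 3.3 and 3.7]{KM}.

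The cone of curves $\NE(X)\subset H_2(X;\R)$ is closed and rational polyhedral. For each face $\sigma$, there is a morphism $f:X\to Y$ with connected fibres onto a normal projective variety, which contracts exactly the curves with class in $\sigma$. Moreover,
\begin{equation}\label{pullback}
f^*\Pic Y=\sigma^\perp\cap \Pic X,
\end{equation}
and a nef line bundle which cuts out exactly $\sigma$ is the pullback of an ample one. We call $f$ elementary if $\sigma$ is a ray. A smooth morphism whose fibres are isomorphic to $\PP^1$ is called a smooth $\PP^1$-fibration.

\begin{thm}[Ando \cite{Ando}, Wi\'sniewski {\cite[Theorem 1.2]{Wis}}]\label{AW}
Let $f:X\to Y$ be an elementary contraction of a Fano manifold, all of whose fibres have dimension at most one. Then $Y$ is smooth, and $f$ is either a conic bundle or the blow-up of a smooth subvariety of codimension two.
\end{thm}

Note that an exceptional fibre of such a blow-up has anticanonical degree one, and so does a line in a singular fibre of a conic bundle. A conic bundle without singular fibres is a smooth $\PP^1$-fibration.

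\begin{thm}[{\cite[Theorem 1.2]{OSWW}}]\label{OSWW}
If every elementary contraction of a Fano manifold $X$ is a smooth $\PP^1$-fibration, then $X$ is isomorphic to the complete flag manifold of a semisimple group.
\end{thm}

Now let $F=G/B$, and $N=\dim F$. We write $W$ for the Weyl group, $\alpha_1,\dots,\alpha_r$ for the simple roots, and $\rho$ for the half sum of the positive roots. We identify $\Pic F=H^2(F;\Z)$ with the weight lattice $\Lambda$, so that the dominant weights are the nef classes and $c_1(F)=2\rho$. The simple coroots form a basis of $H_2(F;\Z)$, and every coroot is primitive in this lattice. Put
\[
\Delta(\lambda)=\prod_{\alpha>0}\langle\lambda,\alpha^\vee\rangle .
\]
This polynomial is square free of degree $N$, and it divides every $W$-anti-invariant polynomial. The Weyl dimension formula reads
\begin{equation}\label{weyl}
\chi(F,\lambda)=\frac{\Delta(\lambda+\rho)}{\Delta(\rho)},\qquad \int_F\lambda^N=N!\,\frac{\Delta(\lambda)}{\Delta(\rho)}.
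\end{equation}
We need two more standard facts.
\begin{enumerate}[(a)]
\item The ring $H^*(F;\Z)$ is torsion free, and $W$ acts on it, extending the action on $\Lambda$. The ring $H^*(F;\Q)$ is the quotient of $\Sym\Lambda_\Q$ by the ideal generated by the $W$-invariants of positive degree \cite{Borel}.
\item The Grothendieck group $K(F)$ is free of finite rank, and it is spanned by line bundles \cite{Dem74,Steinberg}. The pairing $(a,b)\mapsto\chi(F,ab)$ on $K(F)$ is unimodular \cite[Theorem 3.4.1]{Brion}, and $\ch:K(F)\otimes\Q\to H^*(F;\Q)$ is an isomorphism.
\end{enumerate}
We fix a positive definite $W$-invariant element $q_F\in\Sym^2\Lambda_\Q$. By (a), its image in $H^4(F;\Q)$ is zero.

\subsection{Quadratic relations and elementary contractions}

\begin{df}
A quadratic relation of $X$ is an element $q$ in the kernel of the cup product $\Sym^2H^2(X;\Q)\to H^4(X;\Q)$. We regard $q$ as a quadratic form on $H_2(X;\R)$.
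\end{df}

\begin{lem}\label{fibres}
Let $X$ be a Fano manifold, and $f:X\to Y$ be the contraction of an extremal ray $\R_{\geq0}\gamma$. If $q(\gamma)\neq0$ for some quadratic relation $q$, then every fibre of $f$ has dimension at most one.
\end{lem}

\begin{proof}
Suppose a fibre contains an irreducible surface $S$. Choose an ample real class $h$ with $h\cdot\gamma=1$. For each $D\in H^2(X;\R)$, the class $D-(D\cdot\gamma)h$ is pulled back from $Y$ by \eqref{pullback}, so it vanishes on $S$. Therefore,
\[
D\cdot D'\cdot S=(D\cdot\gamma)(D'\cdot\gamma)\,(h^2\cdot S)
\]
for all $D$ and $D'$. By linearity, $0=q(\gamma)\,(h^2\cdot S)$. This is impossible, because $h^2\cdot S>0$.
\end{proof}

\begin{thm}\label{characterization}
The following are equivalent for a Fano manifold $X$.
\begin{enumerate}[(i)]
\item $X$ is a complete flag manifold.
\item $c_1(X)$ is divisible by two, and $X$ has a positive definite quadratic relation.
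\item $-K_X\cdot C\geq2$ for every rational curve $C\subset X$, and the quadratic relations of $X$ have no common zero in $H_2(X;\Q)\setminus\{0\}$.
\end{enumerate}
\end{thm}

\begin{proof}
We saw in Section \ref{review} that (i) implies (ii), and it is clear that (ii) implies (iii). Assume (iii). By Lemma \ref{fibres}, Theorem \ref{AW} applies to every elementary contraction of $X$. Since there is no rational curve of anticanonical degree one, each of them is a smooth $\PP^1$-fibration. Now (i) follows from Theorem \ref{OSWW}.
\end{proof}

\subsection{Examples}

\begin{exmp}
The parity condition in Theorem \ref{characterization} is needed. Suppose $N\geq4$, and let $X\subset F$ be a smooth divisor of class $\rho$. Then $H^2(X;\Z)=\Lambda$ by the Lefschetz theorem, $q_F$ is a quadratic relation of $X$, and $c_1(X)=\rho$. So $X$ is Fano, but it is not a complete flag manifold.
\end{exmp}

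\begin{exmp}\label{quadriccover}
Theorem \ref{introA} fails once $2$ is inverted. Let $G=\operatorname{SL}_{2k}$ with $k\geq2$, and let $Q\to\PP^{2k-1}$ be the double cover branched along a smooth quadric. Then $Q$ is a quadric of odd dimension, so this cover induces an isomorphism on $H^*(-;\Z[\frac12])$ and on $H^2(-;\Z)$. The projection $F\to\PP^{2k-1}$ is a tower of projective bundles. Hence the double cover
\[
X=F\times_{\PP^{2k-1}}Q\longrightarrow F
\]
has the same two properties. If $\omega_1$ is the hyperplane class of $\PP^{2k-1}$, then $c_1(X)=2\rho-\omega_1$. This class is ample and is not divisible by two. Thus $X$ is a Fano manifold with the $\Z[\frac12]$-cohomology ring of $F$, and it is not a complete flag manifold.
\end{exmp}

\begin{exmp}
The Fano condition is needed, even if $G$ is simple. Let $p\in\PP^2$, and let $\cE$ be the rank two bundle given by the Serre construction
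\[
0\to\cO\to\cE\to\mathcal I_p(-1)\to0 .
\]
It has the same Chern classes as $\Omega_{\PP^2}(1)$, so the bundle $X$ of lines in $\cE$ has the integral cohomology ring of $\operatorname{SL}_3/B$. On a line through $p$, the bundle $\cE$ has a subbundle $\cO(1)$ with quotient $\cO(-2)$. The corresponding curve in $X$ has anticanonical degree $3-3=0$. So $X$ is not Fano.
\end{exmp}

\subsection{Related works}
The plan of bounding the fibres of contractions by cohomology and then applying Theorem \ref{OSWW} is due to Weber and Wi\'sniewski \cite{WW}. Lemma \ref{fibres} is a version of their argument which applies to a ray whose position is unknown. What we add is the determination of the parity of $c_1$ from the ring, and the splitting theorem.

For toric Fano manifolds, the cohomology ring does not determine the variety. Cho, Lee, Masuda and Park \cite{CLMP} conjectured that the ring together with $c_1$ does, and Cho \cite{Cho} recently proved that the ring together with the Todd class does. In those statements, both manifolds are assumed to be toric. In ours, no symmetry of $X$ is assumed.

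\section{The parity of the first Chern class}\label{secparity}

Throughout this section, $R=\Z_{(2)}$ and $F=G/B$. Note that an isomorphism of integral cohomology rings gives one over $R$.

\begin{prop}\label{parity}
Let $X$ be a Fano manifold, and suppose there is an isomorphism of graded rings
\[
\Phi:H^*(F;R)\to H^*(X;R)/\tors .
\]
Then $c_1(X)$ is divisible by two in $\Pic X$.
\end{prop}

\begin{proof}
We use $\Phi$ to identify the two rings, and also the rational cohomology rings. Then $\dim X=N$, $\Pic X\otimes R=\Lambda\otimes R$, and $\int_X=e\int_F$ for a unit $e\in R^\times$. Consider the homomorphism
\[
\varphi:K(F)\to\Q,\qquad \varphi(a)=\int_X\ch(a)\td(X).
\]

We first show that $\varphi$ takes values in $R$. Since $K(F)$ is spanned by line bundles, it suffices to show that the polynomial
\[
P(\lambda)=\int_X\exp(\lambda)\td(X)
\]
takes values in $R$ on $\Lambda$. This polynomial has rational coefficients, and it is integer valued on $\Pic X$ by the Riemann--Roch theorem. Given $\lambda\in\Lambda$, write $\lambda=\mu/k$ with $\mu\in\Pic X$ and $k$ odd. Choose integers $k_j$ which converge $2$-adically to $1/k$. Then $P(\lambda)$ is the $2$-adic limit of the integers $P(k_j\mu)$, so it lies in $R$.

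Since the Euler pairing on $K(F)$ is unimodular, there is a class $u\in K(F)\otimes R$ such that $\varphi(a)=\chi(F,au)$ for all $a$. In other words,
\[
\int_F\ch(a)\cdot e\td(X)=\int_F\ch(a)\ch(u)\td(F).
\]
The classes $\ch(a)$ span $H^*(F;\Q)$, so Poincar\'e duality gives
\[
e\td(X)=\ch(u)\td(F).
\]
In degree zero, this says $\rk u=e$. In degree two, it says
\[
\tfrac12\,e\,c_1(X)=c_1(u)+e\rho .
\]
Since $c_1(u)\in\Lambda\otimes R$ and $e$ is a unit, we get $\frac12c_1(X)\in\Pic X\otimes R$. The coordinates of $\frac12c_1(X)$ in a basis of $\Pic X$ therefore lie in $\frac12\Z\cap R=\Z$.
\end{proof}

\begin{rem}
The comparison of two Todd classes by a Chern character goes back to Atiyah and Hirzebruch \cite{AH}, where it comes from a map between the two manifolds. Here there is no map. Its role is played by the fact that $K(F)$ is spanned by line bundles.
\end{rem}

\begin{thm}\label{rigidity}
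Let $X$ be a Fano manifold.
\begin{enumerate}[(i)]
\item If $H^*(X;R)/\tors\cong H^*(F;R)$ as graded rings, then $X\cong F$.
\item Every isomorphism of graded rings $\Phi:H^*(F;\Z)\to H^*(X;\Z)/\tors$ is of the form $f^*\circ w$, where $f:X\to F$ is an isomorphism of varieties and $w\in W$.
\end{enumerate}
\end{thm}

\begin{proof}
The image of $q_F$ is a positive definite quadratic relation of $X$, and $c_1(X)$ is divisible by two by Proposition \ref{parity}. By Theorem \ref{characterization}, $X$ is a complete flag manifold $G'/B'$. By \eqref{weyl}, the given isomorphism matches the polynomials $\Delta$ of $G$ and $G'$ up to a nonzero constant. So (i) follows from Lemma \ref{roots}.

In the situation of (ii), the same lemma provides $f$ and $w$ such that $\Phi=f^*\circ w$ on $\Lambda$. The two maps then agree everywhere, because the rings are torsion free and are rationally generated in degree two.
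\end{proof}

\section{Splitting off a complete flag manifold}\label{secsplit}

In this section, $X$ is a Fano manifold of dimension $n$, together with an isomorphism of graded rings
\begin{equation}\label{tensor}
H^*(X;\Z)/\tors\cong H^*(F;\Z)\otimes A .
\end{equation}
Here $A$ is a graded commutative ring. Its top degree is $2d$, where $d=n-N$. We have $\Pic X=\Lambda\oplus A^2$. For a divisor class $D$ and a curve class $\gamma$, we write $D=(D_F,D_A)$ and $\gamma=(\gamma_F,\gamma_A)$ for the corresponding components. The components of an integral class are integral. The degree form of $X$ is
\begin{equation}\label{degree}
\int_X(x+y)^n=\Delta(x)V(y),\qquad x\in\Lambda_\R,\quad y\in A^2_\R,
\end{equation}
where $V$ is a nonzero homogeneous polynomial of degree $d$.

\begin{thm}\label{splitting}
Suppose $c_1(X)_F\in2\Lambda$. Then $X\cong F\times Y$ for some Fano manifold $Y$.
\end{thm}

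We assume $c_1(X)_F\in2\Lambda$ until the end of the proof, which occupies the next two subsections.

\subsection{The nef cone}

\begin{prop}\label{rays}
Let $f:X\to X'$ be the contraction of an extremal ray $\R_{\geq0}\gamma$ with $\gamma_F\neq0$. Then $f$ is a smooth $\PP^1$-fibration, and the class of a fibre is $(\alpha^\vee,0)$ for some coroot $\alpha^\vee$.
\end{prop}

\begin{proof}
The form $q_F$ is a quadratic relation of $X$, and $q_F(\gamma)=q_F(\gamma_F)>0$. By Lemma \ref{fibres} and Theorem \ref{AW}, $f$ is a blow-up in codimension two or a conic bundle. The first case is excluded by Lemma \ref{noblowup} below.

So $f$ is a conic bundle. By \eqref{pullback}, the degree form vanishes on the hyperplane $\gamma^\perp$. Hence the linear form $\gamma$ divides $\Delta(x)V(y)$. Since $\gamma_F\neq0$, it divides $\Delta$, so $\gamma$ is a positive multiple of $(\alpha^\vee,0)$ for some coroot $\alpha^\vee$. Every curve in a fibre then has class $t(\alpha^\vee,0)$ for a positive integer $t$. Its anticanonical degree is $t\langle c_1(X)_F,\alpha^\vee\rangle$, which is a positive multiple of $2t$. It follows that $f$ has no singular fibre, and that $t=1$ for a fibre.
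\end{proof}

\begin{lem}\label{noblowup}
Suppose $f:X\to X'$ is the blow-up of a smooth irreducible subvariety of codimension two in a smooth projective variety, and $\gamma$ is the class of an exceptional fibre. Then $\gamma_F=0$.
\end{lem}

\begin{proof}
Assume $\gamma_F\neq0$. Since $c_1(X)\cdot\gamma=1$ and $c_1(X)_F\in2\Lambda$, we also have $\gamma_A\neq0$. Let $E$ be the exceptional divisor, and consider the logarithmic derivatives
\[
g(x)=\frac{\partial_{E_F}\Delta(x)}{\Delta(x)},\qquad h(y)=\frac{\partial_{E_A}V(y)}{V(y)} .
\]
Both are homogeneous of degree $-1$. Differentiating \eqref{degree}, we get
\begin{equation}\label{logder}
n\,E\cdot(x+y)^{n-1}=\Delta(x)V(y)\,\bigl(g(x)+h(y)\bigr).
\end{equation}
The left hand side vanishes on $\gamma^\perp=f^*H^2(X';\R)$, because $\dim f(E)=n-2$. Therefore,
\[
g(x)+h(y)=0\quad\text{whenever}\quad x\cdot\gamma_F+y\cdot\gamma_A=0\ \text{ and }\ \Delta(x)V(y)\neq0 .
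\]
Choose $y_0$ with $y_0\cdot\gamma_A=-1$ and $V(y_0)\neq0$, and put $c=-h(y_0)$. Taking $y=(x\cdot\gamma_F)y_0$ gives the first of the following identities, and the second one then follows:
\[
g(x)=\frac{c}{x\cdot\gamma_F},\qquad h(y)=\frac{c}{y\cdot\gamma_A}.
\]
We have $c\neq0$, since the left hand side of \eqref{logder} is positive on ample classes.

Let $m_F$ be the multiplicity of the linear form $\gamma_F$ as a factor of $\Delta$, and $m_A$ be that of $\gamma_A$ as a factor of $V$. Comparing residues, we obtain
\[
c=m_F\,(E_F\cdot\gamma_F)=m_A\,(E_A\cdot\gamma_A).
\]
Thus $m_F,m_A\geq1$, and $m_F=1$ because $\Delta$ is square free. Finally,
\[
-1=E\cdot\gamma=E_F\cdot\gamma_F+E_A\cdot\gamma_A=(m_A+1)(E_A\cdot\gamma_A).
\]
This is impossible, since $E_A\cdot\gamma_A$ is an integer.
\end{proof}

By Proposition \ref{rays}, every extremal ray lies in one of the two summands of $H_2(X;\R)$. Hence
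\[
\NE(X)=\NE_F\times\NE_A,\qquad \Nef(X)=\Nef_F\times\Nef_A,
\]
where the cone $\NE_F$ is generated by coroots. The facets of $\Nef_F$ lie in the hyperplanes $\langle-,\alpha^\vee\rangle=0$. On the other hand, $\Delta$ has no zero in the interior of $\Nef_F$, by \eqref{degree}. So $\Nef_F$ is a closed Weyl chamber. After changing \eqref{tensor} by an element of $W$, we may assume it is the dominant one. We then have smooth $\PP^1$-fibrations
\[
\pi_i:X\to X_i,\qquad i=1,\dots,r,
\]
whose fibres have classes $\alpha_i^\vee$, and these classes generate $\NE_F$.

\subsection{The two projections}
Fix a regular dominant weight $\lambda_0$, and an integral class $y_0$ in the interior of $\Nef_A$. They cut out the faces $\NE_A$ and $\NE_F$ respectively. We denote the contractions of these two faces by
\[
p:X\to Z,\qquad \psi:X\to Y .
\]
Since $\lambda_0^N\neq0=\lambda_0^{N+1}$ and $y_0^d\neq0=y_0^{d+1}$ in $H^*(X;\Q)$, we have $\dim Z=N$ and $\dim Y=d$.

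Let $X_0$ be a general fibre of $\psi$. It is a Fano manifold of dimension $N$. Since $\psi$ contracts the fibres of $\pi_i$, it factors through $\pi_i$. So $\pi_i$ restricts to a smooth $\PP^1$-fibration from $X_0$ onto a general fibre of $X_i\to Y$.

The next lemma uses the reflection argument of Demazure \cite{Dem76}, as in \cite{OSWW}.

\begin{lem}\label{hilbert}
For every $\lambda\in\Lambda$, we have
\[
\chi(X,\lambda)=\chi(X_0,\lambda|_{X_0})=\frac{\Delta(\lambda+\rho)}{\Delta(\rho)} .
\]
\end{lem}

\begin{proof}
Fix $i$, and work in rational cohomology. Let $\Lambda_i\subset\Lambda_\Q$ be the kernel of $\alpha_i^\vee$, which consists of classes pulled back by $\pi_i$. Since $q_F$ is positive definite and invariant under the reflection $s_i$, it is the sum of a positive multiple of $\alpha_i^2$ and an element of $\Sym^2\Lambda_i$. Hence $\alpha_i^2\in H^4(X;\Q)$ is pulled back by $\pi_i$.

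We claim that the relative tangent bundle $T_{\pi_i}$ has class $\alpha_i$. Both classes have degree two on the fibres, so $c_1(T_{\pi_i})=\alpha_i+\pi_i^*v$ for some $v$. The Grothendieck--Riemann--Roch theorem, applied to $R\pi_{i*}\cO_X=\cO_{X_i}$, gives $\pi_{i*}\bigl(c_1(T_{\pi_i})^2\bigr)=0$. The left hand side equals $4v$, which proves the claim.

Now let $l=\langle\lambda+\rho,\alpha_i^\vee\rangle$, and write $\lambda+\frac12\alpha_i=\frac l2\alpha_i+\pi_i^*\mu$. Then
\[
\chi(X,\lambda)=\int_X\exp\Bigl(\frac{l\alpha_i}2\Bigr)\,\frac{\alpha_i/2}{\sinh(\alpha_i/2)}\ \pi_i^*\bigl(\exp(\mu)\td(X_i)\bigr).
\]
The even powers of $\alpha_i$ are pulled back by $\pi_i$, so they do not contribute. Thus the right hand side is an odd function of $l$ for fixed $\mu$. Replacing $\lambda+\rho$ by $s_i(\lambda+\rho)$ changes $l$ to $-l$ and fixes $\mu$.

We conclude that $\chi(X,\lambda)$ is a $W$-anti-invariant polynomial in $\lambda+\rho$. Its degree is at most $N$, because $\lambda^{N+1}=0$. So it is a constant multiple of $\Delta(\lambda+\rho)$, and the constant is determined by $\chi(\cO_X)=1$. The same argument applies to the restrictions of the fibrations $\pi_i$ to $X_0$.
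\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
The morphism $(p,\psi):X\to Z\times Y$ contracts no curve, so it is finite. In particular, $p|_{X_0}:X_0\to Z$ is finite, and it is surjective for dimension reasons.

Write $\lambda_0=p^*L$ with $L$ ample on $Z$. For $k\gg0$, the Kodaira vanishing theorem and Lemma \ref{hilbert} give
\[
\chi(Z,kL)=h^0(Z,kL)=h^0(X,k\lambda_0)=\chi(X,k\lambda_0)=\chi(X_0,k\lambda_0|_{X_0}).
\]
Comparing the coefficients of $k^N$, we see that $p|_{X_0}$ has degree one. Since $X_0$ is a general fibre of $\psi$, the finite morphism $(p,\psi)$ is birational. Its target is normal, so it is an isomorphism. It follows that $Z\cong X_0$ and $Y$ are Fano manifolds.

It remains to identify $Z$. By \eqref{pullback}, $p^*$ identifies $\Pic Z$ with $\Lambda$. The cone $\NE(Z)=p_*\NE(X)$ is generated by $\alpha_1^\vee,\dots,\alpha_r^\vee$. So the elementary contractions of $Z\cong X_0$ are the restrictions of the $\pi_i$, and $Z$ is a complete flag manifold by Theorem \ref{OSWW}. By Lemma \ref{hilbert}, its degree form is a multiple of $\Delta$. Hence $Z\cong F$ by Lemma \ref{roots}.
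\end{proof}

\subsection{Products up to homotopy}

\begin{cor}\label{homotopysplit}
Let $X$ be a Fano manifold which is homotopy equivalent to $F\times M$ for some CW complex $M$. Then $X\cong F\times Y$ for some Fano manifold $Y$.
\end{cor}

\begin{proof}
The K\"unneth formula gives \eqref{tensor} with $A=H^*(M;\Z)/\tors$. We need to check that $c_1(X)_F\in2\Lambda$.

We use cohomology with coefficients in $\Z/2$. The top degree of $H^*(M)$ is $2d$, and we let $m$ be the nonzero class in this degree. For $a\in H^{2N-2}(F)$, the formulas of Wu and Cartan give
\[
c_1(X)_F\cdot a\cdot m=c_1(X)\cdot a\cdot m=\Sq^2(a\cdot m)=\Sq^2(a)\cdot m=c_1(F)\cdot a\cdot m=0 .
\]
Here we used that $\Sq^1m=\Sq^2m=0$, and that $c_1(F)=2\rho$. By Poincar\'e duality on $F$, the class $c_1(X)_F$ vanishes modulo two. The result now follows from Theorem \ref{splitting}.
\end{proof}

\begin{exmp}
The Hirzebruch surface $\PP(\cO\oplus\cO(2))$ is diffeomorphic to $\PP^1\times\PP^1$, and its anticanonical class is nef and big. So the ampleness of $-K_X$ is needed in Corollary \ref{homotopysplit}.
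\end{exmp}

\begin{exmp}
In contrast with Theorem \ref{rigidity}, one cannot replace $\Z$ by $\Z_{(2)}$ in Theorem \ref{splitting}. Let $X$ be the blow-up of $\PP^3$ along a line. Then
\[
H^*(X;\Z)=\Z[x,y]/\bigl(x^2,\ y^2(y-x)\bigr),\qquad c_1(X)=x+3y .
\]
If we put $z=y-x/3$, the relations become $x^2=z^3=0$, and $c_1(X)=2x+3z$. So over $\Z_{(2)}$, the Fano manifold $X$ has the cohomology ring and the first Chern class of $\PP^1\times\PP^2$. It is not a product. In the notation of Lemma \ref{noblowup}, this is the case $m_A=2$ and $E_A\cdot\gamma_A=-\frac13$.
\end{exmp}

\appendix

\section{Comparison of root systems}\label{appendix}

Let $F=G/B$ and $F'=G'/B'$ be complete flag manifolds. We use primes for the objects attached to $G'$.

\begin{lem}\label{roots}
Let $R=\Z$ or $R=\Z_{(2)}$, and let $\phi:\Lambda\otimes R\to\Lambda'\otimes R$ be an isomorphism such that $\Delta'\circ\phi$ is a nonzero multiple of $\Delta$. Then $F'\cong F$. If $R=\Z$, then $\phi=f^*\circ w$ for some isomorphism $f:F'\to F$ and some $w\in W$.
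\end{lem}

\begin{proof}
The transpose $\phi^t$ gives a bijection between the lines spanned by the coroots of $G'$ and those spanned by the coroots of $G$. Hence $\phi$ maps Weyl chambers to Weyl chambers. After composing with an element of $W$, we may assume it matches the dominant chambers. We can then number the simple coroots so that
\[
\phi^t(\alpha_i'^{\vee})=t_i\,\alpha_i^\vee,\qquad t_i>0 .
\]
Each $t_i$ is a unit of $R$, because the simple coroots form bases of the dual lattices.

For $i\neq j$, let $S_{ij}$ be the set of ratios $b/a$, taken over the coroots $a\alpha_i^\vee+b\alpha_j^\vee$ with $a,b>0$. It is given by the following table, in which the two entries for a multiple edge correspond to its two orientations.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|}
\hline
Edge between $i$ and $j$ & $S_{ij}$\\
\hline
none & $\varnothing$\\
\hline
simple & $\{1\}$\\
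\hline
double & $\{1,2\}$ or $\{\frac12,1\}$\\
\hline
triple & $\{1,\frac32,2,3\}$ or $\{\frac13,\frac12,\frac23,1\}$\\
\hline
\end{tabular}
\end{center}
We have $S_{ij}=(t_j/t_i)\,S'_{ij}$. So corresponding edges of the two Dynkin diagrams have the same multiplicity. If a double edge had opposite orientations, then $t_j/t_i=2^{\pm1}$, which is not a unit of $R$. A triple edge forms a whole component of type $G_2$. Therefore the Dynkin diagrams are isomorphic, and $F'\cong F$.

If $R=\Z$, then all $t_i$ are equal to $1$, and every orientation is preserved. So $\phi$ is induced by an isomorphism of Dynkin diagrams, and hence by an isomorphism $F'\to F$.
\end{proof}

\end{document}
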